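# Noether's Problem for Linear Groups over $\mathbb Z/N\mathbb Z$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a field $K$ and a finite group $G$, write $K(G)$ for the field of invariants of the regular representation. Noether's problem is the question whether $K(G)$ is rational over $K$. Let $\Gamma$ be a closed subgroup of $GL_n(\mathbb Z_p)$ which is not virtually solvable, and let $G_k$ be its image modulo $p^k$. We show that, for all large $k$ and every field $K$ of characteristic zero, $K(G_k)$ is not even retract rational. Consequently $GL_n(\mathbb Z/N)$, $SL_n(\mathbb Z/N)$ and $Sp_{2n}(\mathbb Z/N)$, for $n\ge2$, have no generic polynomial in characteristic zero once $N$ is divisible by a high power of a prime. For $GL_2$ and $SL_2$ the cube of a prime $p\ge5$ is enough.

## §1. Introduction

A finite group $G$ permutes the variables of $K(x_g:g\in G)$ by $h\cdot x_g=x_{hg}$, and $K(G)$ denotes the fixed field. Noether's problem concerns the rationality of $K(G)$ over $K$. A weaker property is retract rationality, which for infinite $K$ is equivalent to the existence of a generic polynomial for $G$ over $K$ [Sa2; JLY]. This article treats both questions for linear groups over the rings $\mathbb Z/N$.

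We begin with what is known for $p$-groups.

**Theorem 1.1** (Chu and Kang [CK]; Kang [Ka]). *If the $p$-group $G$ is metacyclic or has order at most $p^4$, then $\mathbb C(G)$ is rational.*

**Theorem 1.2** (Hu and Kang [HK]). *Let $G$ be a non-abelian group of order $p^n$ with a cyclic subgroup of index $p$, and let $\zeta$ be a primitive $p^{n-1}$-th root of unity. If $[K(\zeta):K]$ divides $p$, then $K(G)$ is rational.*

**Theorem 1.3** (Saltman [Sa1]; Bogomolov [Bo]; Peyre [Pe2]; Hoshi, Kang and Yamasaki [HKY]). *For every prime $p$ some $p$-group $G$ has $\mathbb C(G)$ not retract rational. For odd $p$ there are examples with trivial unramified Brauer group, detected by unramified cohomology of degree three.*

For the standard families of groups the published results over $\mathbb C$ point the other way.

**Theorem 1.4** (Kunyavskii [Ku]; [HKY]; Scavia, Tschinkel and Zhang [STZ]). *The unramified Brauer group of $\mathbb C(G)$ vanishes for every finite simple group $G$. All unramified cohomology groups $H^i_{nr}(\mathbb C(G),\mathbb Q/\mathbb Z)$, $i\ge2$, vanish for $G=SL_2(\mathbb F_q)$, $PSL_2(\mathbb F_q)$ and $PGL_2(\mathbb F_q)$. The field $K(A_n)$ is rational for every $K$ and $n$.*

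Serre showed that $\mathbb Q(SL_2(\mathbb F_q))$ is not rational when $q\equiv7,9\pmod{16}$ [GMS, §34], but his obstruction disappears over $\mathbb C$. As far as we know, no negative answer over $\mathbb C$ was known for any of the groups $GL_n(\mathbb Z/N)$, $SL_n(\mathbb Z/N)$, $Sp_{2n}(\mathbb Z/N)$. Our main result supplies such answers in every rank and at every prime.

**Theorem 1.5.** *Let $p$ be any prime and $\Gamma$ a closed subgroup of $GL_n(\mathbb Z_p)$ which is not virtually solvable. Let $G_k$ be its image in $GL_n(\mathbb Z/p^k)$. There are $\varepsilon>0$ and $k_0$ such that, for all $k\ge k_0$:*

(i) *$H^3_{nr}(\mathbb C(G_k),\mathbb Q/\mathbb Z)$ has an element of order at least $p^{\varepsilon k}$;*

(ii) *for every field $K$ of characteristic zero, $K(G_k)$ is not retract rational. Hence it is not stably rational, and $G_k$ has no generic polynomial over $K$.*

The hypothesis on $\Gamma$ cannot be dropped, since Theorem 1.1 applies to all finite quotients of a metacyclic pro-$p$ group.

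**Corollary 1.6.** *Let $\mathbf G$ be a split reductive group over $\mathbb Z$ which is not a torus, and let $p$ be a prime. There is $k_0$ such that $K(\mathbf G(\mathbb Z/N))$ is not retract rational whenever $p^{k_0}\mid N$ and $\operatorname{char}K=0$.*

For $2\times2$ matrices we obtain an explicit bound.

**Theorem 1.7.** *Suppose that $p^3\mid N$ for some prime $p\ge5$. Let $G$ be one of $SL_2(\mathbb Z/N)$, $GL_2(\mathbb Z/N)$, $PSL_2(\mathbb Z/N)$, $PGL_2(\mathbb Z/N)$. Then $K(G)$ is not retract rational for any field $K$ of characteristic zero.*

The exponent 3 is optimal for the obstruction we use. If $p^3\nmid N$, the Sylow $p$-subgroup of $SL_2(\mathbb Z/p^k)$, $p^k\,\|\,N$, has order at most $p^4$. By Theorem 1.1, the unramified cohomology of $\mathbb C(SL_2(\mathbb Z/p^k))$ then has no $p$-torsion. We do not decide Noether's problem for small $k$, in particular over finite fields, and we do not compute $k_0$ in general.

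Here is the plan of the proofs. By Peyre's work we need a class in $H^4(G_k,\mathbb Z)$ which has no residues and is not a combination of Chern classes. We find one by comparing orders. The invariant 3-form of the Lie algebra gives a class of order about $p^{2k}$, while residues and Chern classes are each killed by about $p^k$. So one of the last two bounds has to be improved.

For the Chern classes we use the cyclotomic Galois action, taking a loose cue from [HK]. There an automorphism $\lambda$ of the cyclotomic field acts alongside $G$, and different cases are identified by letting $\lambda$ and an element of $G$ exchange roles. Here $\lambda$ acts on representations instead of on variables. For $SL_2$, a suitable $\lambda$ acts on characters exactly as conjugation by a diagonal matrix does. In higher rank no such matrix is available, but we show that $\lambda$ still fixes $2c_2$. Since $\lambda:\zeta\mapsto\zeta^t$ multiplies $c_2$ by $t^2$, this bounds the order of $c_2$.

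The Galois action on Chern classes goes back to Grothendieck [Gr]. Step 1 of Proposition 4.2 is a $p$-adic form of a lemma of Bott [Bt]. The order $p^{2k-2}$ which appears in Section 3 agrees with the known $p$-part of $K_3(\mathbb Z/p^k)$ [ALS], although we do not use that computation.

Section 2 collects the tools. Theorem 1.7 is proved in Section 3, and Theorem 1.5 and Corollary 1.6 in Section 4.

**Standing Notations.** For a finite group $G$ we identify $H^3(G,\mathbb Q/\mathbb Z)$ with $H^4(G,\mathbb Z)$. We write $\operatorname{Ch}(G)$ for the subgroup generated by the classes $c_2(V)$ of complex representations $V$. Cohomology of profinite groups is continuous cohomology. The image of $\xi\in H^3(\Gamma,\mathbb Q_p)$ in $H^3(\Gamma,\mathbb Q_p/\mathbb Z_p)$ is written $[\xi]$. The symbol $O(1)$ denotes a quantity bounded in terms of the $p$-adic group under discussion, independently of $k$ and of any other variable.

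## §2. Generalities

**Theorem 2.1** ([CTO; Me]). *If $\mathbb C(G)$ is retract rational, then $H^3_{nr}(\mathbb C(G),\mathbb Q/\mathbb Z)=0$.*

If $K(G)$ is retract rational for one field $K$ of characteristic zero, then so is $\mathbb C(G)$. Indeed, the retraction is defined over a finitely generated subfield of $K$, and this subfield embeds in $\mathbb C$.

Let $g\in G$ have centralizer $C$. Multiplication $C\times\langle g\rangle\to G$ sends $z\in H_2(C,\mathbb Z)$ and $[g]\in H_1(\langle g\rangle,\mathbb Z)$ to a class $z\cdot[g]\in H_3(G,\mathbb Z)$. For $\alpha\in H^3(G,\mathbb Q/\mathbb Z)$ define the *residue*
$$\partial_g\alpha\in H^2(C,\mathbb Q/\mathbb Z)=\operatorname{Hom}(H_2(C,\mathbb Z),\mathbb Q/\mathbb Z),\qquad \partial_g\alpha(z)=\alpha(z\cdot[g]).$$
Up to sign, the maps $\partial_{H,g}$ of [Pe2] are the restrictions of $\partial_g$ to the subgroups $H\subset C$. We call $\alpha$ *unramified* if $\partial_g\alpha=0$ for all $g\in G$.

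**Theorem 2.2** (Peyre [Pe1, Corollaries 3.1.3 and 3.1.9; Pe2, §4]). *For any finite group $G$, the kernel of the inflation map*
$$H^3(G,\mathbb Q/\mathbb Z)\to H^3(\mathbb C(G),\mathbb Q/\mathbb Z)$$
*is $\operatorname{Ch}(G)$. The image of $\alpha$ lies in $H^3_{nr}(\mathbb C(G),\mathbb Q/\mathbb Z)$ if and only if $\alpha$ is unramified.*

Both assertions include the prime 2.

**Lemma 2.3.** (i) *Pull-backs and corestrictions of unramified classes are unramified.*

(ii) *The class $\partial_g\alpha$ is killed by the order of $g$. It is also killed by the index in $C$ of any cyclic subgroup.*

(iii) *Let $u:P\to G$ be a homomorphism and $\alpha$ an unramified class on $G$. If $p^b\operatorname{Ch}(P)=0$ and $u^*\alpha$ has order divisible by $p^a$, where $a>b$, then $H^3_{nr}(\mathbb C(G),\mathbb Q/\mathbb Z)$ has an element of order $p^{a-b}$.*

*Proof.* (i) For pull-backs this follows from the definition. For corestrictions use Theorem 2.2 and the fact that corestriction along a finite extension of function fields preserves unramified cohomology [Ro].

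(ii) The class $[g]$ is killed by the order of $g$. A cyclic group $T$ has $H^2(T,\mathbb Q/\mathbb Z)=0$, so restriction and corestriction give the second claim.

(iii) If $m\alpha\in\operatorname{Ch}(G)$, then $mu^*\alpha\in\operatorname{Ch}(P)$, so $p^{a-b}\mid m$. Now apply Theorem 2.2. $\square$

Let $t$ be an integer prime to $|G|$. Let $\lambda_t$ be the automorphism of the cyclotomic field which raises the $|G|$-th roots of unity to the power $t$. The conjugate representation $V^{\lambda_t}$ has character $g\mapsto\operatorname{tr}(g^t\mid V)$. Put $s(V)=c_1(V)^2-2c_2(V)$, which is additive in $V$.

**Lemma 2.4.** (i) *$c_i(V^{\lambda_t})=t^ic_i(V)$.*

(ii) *If $\chi$ is a linear character of a subgroup $H$ of $G$, then*
$$(t^2-1)\,s(\operatorname{Ind}_H^G\chi)=(t+1)\operatorname{Cor}_H^G\big(c_1(\chi^{t-1})\,c_1(\chi)\big).$$

*Proof.* Part (i) follows from the splitting principle, because $V^{\lambda_t}$ is the $t$-th Adams operation applied to $V$.

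The formulae of Fulton and MacPherson for induced bundles ([FM, Corollary 5.3], recalled in [Pe2, §4]) give
$$s(\operatorname{Ind}\chi)=\operatorname{Cor}(c_1(\chi)^2)+s(\operatorname{Ind}1).$$
Subtract this from the same identity for $\chi^t$. Since $\operatorname{Ind}\chi^t=(\operatorname{Ind}\chi)^{\lambda_t}$, part (i) gives (ii). $\square$

**Theorem 2.5** (Lazard [La, Chapter V]; Serre [Se]). *Let $\Gamma$ be a compact $p$-adic Lie group of dimension $d$ with Lie algebra $\mathfrak g$.*

(i) *The $\mathbb Z_p$-modules $H^i(\Gamma,\mathbb Z_p)$ are finitely generated.*

(ii) *For a finite-dimensional continuous $\mathbb Q_p$-representation $W$, the group $H^i(\Gamma,W)$ can be computed with locally analytic cochains. It is naturally isomorphic to $H^i(\mathfrak g,W)^\Gamma$.*

(iii) *If $\Gamma$ is a torsion-free pro-$p$ group, it is a Poincaré group of dimension $d$ with orientation character $\det\operatorname{Ad}$.*

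Suppose that $\mathfrak g\ne0$ is semisimple, with Killing form $B$. The cocycle $B([X,Y],Z)$ defines a non-zero class in $H^3(\mathfrak g,\mathbb Q_p)$ which is fixed by every automorphism of $\mathfrak g$. The corresponding element $\omega\in H^3(\Gamma,\mathbb Q_p)$ is called the *Cartan class*. By Theorem 2.5(i), the class $[p^{-a}\omega]$ has order at least $p^{a-O(1)}$.

## §3. Proof of Theorem 1.7

Let $p\ge5$, and let $p^k$ be the exact power of $p$ dividing $N$, so that $k\ge3$. Put $E=\begin{pmatrix}0&1\\0&0\end{pmatrix}$.

Let $I\subset SL_2(\mathbb Z_p)$ consist of the matrices congruent to $1+bE$ modulo $p$ for some $b$. Let $J\subset I$ be the kernel of reduction modulo $p^k$. Then $P=I/J$ is a Sylow $p$-subgroup of $SL_2(\mathbb Z/p^k)$, of order $p^{3k-2}$.

If $g\equiv1+bE\pmod p$, then $(g-1)^2\equiv0\pmod p$. Since $p\ge5$, this gives $(g-1)^p\equiv0\pmod{p^2}$. The binomial theorem and induction yield
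$$g^{p^m}\equiv1+p^mbE\pmod{p^{m+1}}\qquad(m\ge0).\tag{1}$$

**Theorem 3.1.** *The group $\operatorname{Ch}(P)$ is killed by $p^{k-1}$. There is an unramified class $\gamma\in H^3(P,\mathbb Q_p/\mathbb Z_p)$ whose inflation to $I$ has order $p^k$.*

*Proof.* **Step 1.** Put $t=1+p^{k-1}$ and $D=\operatorname{diag}(u,u^{-1})\in P$, where $u^2=t$ and $u\equiv1\pmod{p^{k-1}}$. Let $g\in P$ be congruent to $1+bE$ modulo $p$. By (1),
$$g^t=g(1+p^{k-1}bE)=g+p^{k-1}bE=DgD^{-1}.$$
Thus $\lambda_t$ acts on characters as conjugation by $D$, and so $V^{\lambda_t}\cong V$ for every representation $V$ of $P$. Lemma 2.4(i) gives $(t^2-1)c_2(V)=0$. Hence $p^{k-1}\operatorname{Ch}(P)=0$.

**Step 2.** Since $p\ge5$, the group $I$ is torsion-free. By Theorem 2.5(iii), $I$ and $J$ are orientable Poincaré groups of dimension 3.

With coefficients $M=\mathbb Q_p/\mathbb Z_p$, we therefore have $H^3(I,M)\cong M$, and corestriction $H^3(J,M)\to H^3(I,M)$ is bijective. It follows that the kernel of restriction $H^3(I,M)\to H^3(J,M)$ is cyclic of order $[I:J]=p^{3k-2}$. Let $\xi$ be a generator.

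The group $H^2(J,M)$ is dual to $H^1(J,\mathbb Z_p)=0$. The commutator subgroup of $J$ is the congruence subgroup of level $p^{2k}$, so $H^1(J,M)$ is killed by $p^k$.

In the spectral sequence $H^i(P,H^j(J,M))\Rightarrow H^{i+j}(I,M)$, the term $E_2^{1,2}$ is thus zero and $E_2^{2,1}$ is killed by $p^k$. So $p^k\xi$ is the inflation of a class $\alpha\in H^3(P,M)$. Note that $p^k\xi$ has order $p^{2k-2}$.

**Step 3.** We prove that $\gamma=p^{k-2}\alpha$ is unramified.

If a matrix $X$ is not scalar modulo $p$, its centralizer in $SL_2(\mathbb Z/p^m)$ is the group of norm one elements of $(\mathbb Z/p^m)[X]$. This group has order $p^{m-1}(p\pm1)$ or $2p^m$, so its $p$-part is at most $p^m$.

Let $g\in P$ have centralizer $C$ in $P$, and put $\theta=\partial_g\alpha$.

*Case 1: $g\not\equiv1\pmod p$.* By (1), $g$ has order $p^k$. Hence $C=\langle g\rangle$ and $\theta=0$.

*Case 2: $g=1+pX$ with $X\not\equiv0\pmod p$.* Here $g$ has order $p^{k-1}$, and $X$ is not scalar modulo $p$ because its trace is divisible by $p$. The image of $C$ modulo $p^{k-1}$ centralizes $X$. So $|C|\le p^{k-1}p^3$, that is, $[C:\langle g\rangle]\le p^3$.

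For $h\in C$, the commutator pairing of $\theta$ takes on $(h,g)$ the value $\pm\alpha([h]\cdot[g]\cdot[g])$. This value is zero, because $[g]\cdot[g]\in H_2(\langle g\rangle,\mathbb Z)=0$. So $g$ acts by a scalar in an irreducible projective representation of $C$ with multiplier $\theta$.

The degree $f$ of this representation is a power of $p$ with $f^2\le[C:\langle g\rangle]\le p^3$. Hence $f\le p$. Taking determinants gives $f\theta=0$, so $p\theta=0$.

*Case 3: $g\equiv1\pmod{p^2}$.* The order of $g$ divides $p^{k-2}$, so $p^{k-2}\theta=0$ by Lemma 2.3(ii).

As $k\ge3$, we have $p^{k-2}\theta=0$ in every case. The inflation of $\gamma$ is $p^{2k-2}\xi$, which has order $p^k$. $\square$

*Proof of Theorem 1.7.* Regard $I$ as a subgroup of $\bar\Gamma=PGL_2(\mathbb Z_p)$, and $P$ as a subgroup of $\bar G=PGL_2(\mathbb Z/p^k)$. Both have index $p^2-1$. The class $\beta=\operatorname{Cor}_P^{\bar G}\gamma$ is unramified by Lemma 2.3(i).

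Since $H^4(I,\mathbb Z_p)=0$, the group $H^3(I,M)$ is the image of $H^3(I,\mathbb Q_p)=\mathbb Q_p\omega$. The Cartan class extends to $\bar\Gamma$, so the inflation of $\gamma$ to $I$ is the restriction of a class on $\bar\Gamma$. Therefore the pull-back of $\beta$ to $I$ is $p^2-1$ times the inflation of $\gamma$. In particular $\beta|_P$ has order at least $p^k$.

For each of the four groups $G$, the Chinese remainder theorem gives homomorphisms $P\to G\to\bar G$ whose composite is the inclusion. Apply Lemma 2.3(iii) to the pull-back of $\beta$ to $G$, with $a=k$ and $b=k-1$. Theorem 2.1 finishes the proof. $\square$

## §4. Proof of Theorem 1.5

We first study standard groups with a simple Lie algebra. The prime $p$ is now arbitrary.

Let $\mathfrak s$ be a simple Lie algebra over $\mathbb Q_p$ of dimension $d$. Let $L\subset\mathfrak s$ be a lattice with $[L,L]\subset p^2L$. The Campbell–Hausdorff formula makes $S=\exp L$ a uniform pro-$p$ group, with open normal subgroups $S_i=\exp(p^iL)$. We use the following facts [DDMS, Chapters 4 and 9].

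- The logarithm carries the cosets of $S_i$ to the additive cosets of $p^iL$.
- For $i\le m\le2i$, it identifies $S_i/S_m$ with $p^iL/p^mL$ as an $S$-module, where $\exp Y$ acts by $e^{\operatorname{ad}Y}$.
- The group $S_i/S_{i+1}$ is central in $S/S_{i+1}$, and $p$-th powers of elements of $S_i$ lie in $S_{i+1}$.

For $Y\in L$, the operator $e^{\operatorname{ad}Y}-1$ is $\operatorname{ad}Y$ followed by an automorphism of the lattice $L$. So $\exp Y$ fixes $X$ modulo $p^mL$ exactly when $[Y,X]\in p^mL$. The same holds on the dual lattice $L^*$.

**Lemma 4.1.** *Put $r=2$ if $d=3$, and $r=4$ if $d>3$.*

(i) *For $X\in L\setminus pL$, the stabilizer in $S$ of $X$ modulo $p^mL$ has index at least $p^{rm-O(1)}$. The same holds for $\xi\in L^*\setminus pL^*$.*

(ii) *Suppose that $d>3$. An irreducible representation of $S/S_m$ which is non-trivial on $S_{m-1}$ has dimension at least $p^{2m-O(1)}$.*

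*Proof.* (i) We claim that $\operatorname{ad}X$ has rank at least $r$ for every $X\ne0$ in $\mathfrak s$. Over $\overline{\mathbb Q}_p$, the Galois group permutes the simple ideals of $\mathfrak s$ transitively, so $X$ has a non-zero component in each of them. A non-zero adjoint orbit in a simple Lie algebra has dimension at least 2, and at least 4 unless the type is $A_1$ [CM]. The claim follows.

By compactness of $L\setminus pL$, some $r\times r$ minor of $\operatorname{ad}X$ has valuation $O(1)$. Hence $\{Y\in L:[Y,X]\in p^mL\}$ has index at least $p^{rm-O(1)}$. The Killing form identifies $\mathfrak s^*$ with $\mathfrak s$, so the same argument applies to $L^*$.

(ii) We may assume that $m\ge2$. Put $i=\lceil m/2\rceil$. The representation contains a character of the abelian normal subgroup $S_i/S_m$ which is non-trivial on $S_{m-1}$. This character is given by some $\xi\in L^*\setminus pL^*$ modulo $p^{m-i}$. All its $S$-conjugates occur as well, and by (i) there are at least $p^{4(m-i)-O(1)}$ of them. $\square$

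**Proposition 4.2.** *Let $\omega\in H^3(S,\mathbb Q_p)$ be the Cartan class. There is a constant $c$ such that, for every $k$, the class $[p^{c-2k}\omega]$ is inflated from $S/S_k$.*

*Proof.* **Step 1.** Let $\Omega^q$ be the space of locally analytic 1-forms on $S^q$. The alternating sum $\delta$ of the pull-backs along the face maps of the bar construction makes $\Omega^\bullet$ a complex. We show that $H^3(\Omega^\bullet)=0$.

Let $\tilde\Omega^q$ be the space of locally analytic 1-forms on $S^{q+1}$ which are invariant under diagonal left translation. Its differential $\delta$ comes from omitting coordinates. Evaluation on the vector fields of the action gives an exact sequence of complexes
$$0\to\Omega^\bullet\to\tilde\Omega^\bullet\to C^\bullet(S,\mathfrak s^*)\to0,$$
whose last term consists of the homogeneous locally analytic cochains. The last map is onto because the cochain $v$ is the image of the form $\langle v,dx_0\,x_0^{-1}\rangle$.

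Write $\theta\in\tilde\Omega^q$ as $\sum_i\theta_i$, where $\theta_i(x_0,\dots,x_q)$ is a cotangent vector at $x_i$. Define $h\theta\in\tilde\Omega^{q-1}$ by
$$(h\theta)_i(x_0,\dots,x_{q-1})=\theta_{i+1}(x_i,x_0,\dots,x_{q-1}).$$
In $(h\delta\theta)_i$, omission of the inserted first coordinate gives $\theta_i$, and the other terms cancel against $(\delta h\theta)_i$. Thus $h\delta+\delta h=1$, and $\tilde\Omega^\bullet$ is acyclic.

It follows that $H^3(\Omega^\bullet)\cong H^2(S,\mathfrak s^*)$. This group is zero by Theorem 2.5(ii) and Whitehead's lemma.

**Step 2.** Represent $\omega$ by a locally analytic cocycle $f:S^3\to\mathbb Q_p$. Then $\delta(df)=0$, so Step 1 gives $\mu\in\Omega^2$ with $df=\delta\mu$.

Identify $S$ with $L$ by the logarithm. The cosets of $(S_k)^q$ in $S^q$ become the balls $x+p^kL^q$. Choose a point $x_B$ in each ball $B\subset S^2$, and define a continuous cochain $\varphi$ by
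$$\varphi(x)=\mu_{x_B}(x-x_B)\qquad(x\in B).$$

Below, $\equiv$ means congruence modulo $p^{2k-O(1)}$. The functions $f$, $\mu$ and the face maps are locally analytic on compact sets and do not depend on $k$, so their Taylor estimates are uniform. For $x,x'$ in one ball of $S^2$ we have
$$\varphi(x')-\varphi(x)\equiv\mu_x(x'-x).$$

Let $y,y'$ lie in one ball of $S^3$. Each face map $F:S^3\to S^2$ sends them into one ball, because $S_k$ is normal. Moreover $F(y')-F(y)\equiv dF_y(y'-y)$. Therefore
$$\delta\varphi(y')-\delta\varphi(y)\equiv(\delta\mu)_y(y'-y)=df_y(y'-y)\equiv f(y')-f(y).$$

So, for a constant $c$ independent of $k$, the cocycle $p^{c-2k}(f-\delta\varphi)$ is constant modulo $\mathbb Z_p$ on each ball. It thus defines a cocycle on $S/S_k$ with values in $\mathbb Q_p/\mathbb Z_p$, and the inflation of this cocycle represents $[p^{c-2k}\omega]$. $\square$

In the next two propositions put $P=S/S_k$ and $P_i=S_i/S_k$. The exponent of $P$ is $p^k$.

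**Proposition 4.3.** *There is an integer $e$ such that $p^e\alpha$ is unramified for every $\alpha\in H^3(P,\mathbb Q/\mathbb Z)$. One may take $e=k$ for any $d$, and $e=2k/3+O(1)$ for $d=3$.*

*Proof.* The first value works by Lemma 2.3(ii). Suppose that $d=3$, and write $g=\exp(p^jX)$ with $X\in L\setminus pL$ and $0\le j<k$. Then $g$ has order $p^{k-j}$.

The centralizer $C$ of $g$ is the stabilizer of $X$ modulo $p^{k-j}L$. By Lemma 4.1(i), $|C|\le p^{3k-2(k-j)+O(1)}$. It contains the cyclic group generated by $\exp X$, which has order $p^k$ and hence index at most $p^{2j+O(1)}$.

By Lemma 2.3(ii), $\partial_g\alpha$ is killed by both $p^{k-j}$ and $p^{2j+O(1)}$. Finally $\min(k-j,2j)\le2k/3$. $\square$

**Proposition 4.4.** *Put $j=0$ if $d=3$, and $j=\lfloor k/(d+3)\rfloor$ if $d>3$. For large $k$, the group $\operatorname{Ch}(P)$ is killed by $p^{k-j+2}$.*

*Proof.* Put $t=1+p^{k-j}$.

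**Step 1.** Let $H\subset H_1$ be subgroups of $P$ with $[H_1:H]\ge p^k$. We claim that $\operatorname{Cor}_H^{H_1}\chi=1$ for every linear character $\chi$ of $H$.

First let $A\subset A'$ be subgroups of $P$ of index $p$, and choose $z\in A'\setminus A$. The transfer of $x\in A'$ is represented by $x^p$ if $x\notin A$, and by $\prod_{i=0}^{p-1}z^{-i}xz^i$ if $x\in A$. If $x\in P_a$, both expressions lie in $A\cap P_{a+1}$, because $P_a/P_{a+1}$ is central of exponent $p$. So if a character of $A$ is trivial on $A\cap P_{a+1}$, its corestriction is trivial on $A'\cap P_a$.

Apply this along a chain of subgroups of index $p$ from $H$ to $H_1$. We start from $P_k=1$ and reach $P_0=P$ after $k$ steps, which proves the claim.

**Step 2.** We show that $(t^2-1)s(V)=0$ for every representation $V$ of $P$. The irreducible representations of a $p$-group are monomial and $s$ is additive. So we may take $V=\operatorname{Ind}_H^P\chi$ with $\chi$ linear. Put $\nu=\chi^{t-1}=\chi^{p^{k-j}}$. By Lemma 2.4(ii), it suffices to prove that
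$$\operatorname{Cor}_H^P\big(c_1(\nu)c_1(\chi)\big)=0.\tag{2}$$

If $d=3$, then $\nu=1$ and (2) is clear. Assume that $d>3$. The group $P_j$ has exponent $p^{k-j}$, so $\nu$ is trivial on $H\cap P_j$. Hence $\nu$ extends to a character $\tilde\nu$ of $H_1=HP_j$.

*Case 1: $[H_1:H]\ge p^k$.* The projection formula and Step 1 give
$$\operatorname{Cor}_H^{H_1}\big(c_1(\nu)c_1(\chi)\big)=c_1(\tilde\nu)\,c_1(\operatorname{Cor}_H^{H_1}\chi)=0,$$
and (2) follows.

*Case 2: $[H_1:H]<p^k$.* Then $\dim V=[P:H]<p^{k+dj}$. Let $m$ be least such that $P_m$ acts trivially on $V$. If $m>0$, apply Lemma 4.1(ii) to an irreducible constituent of $V$ which is non-trivial on $P_{m-1}$. In any case we obtain
$$2m\le k+dj+O(1)\le2k-3j+O(1).$$
For large $k$ this gives $m\le k-j$. Now $P_m\subset\ker\chi$, and every $p^m$-th power lies in $P_m$. So $\nu=1$, and (2) holds.

**Step 3.** We have $2c_2(V)=s(\det V)-s(V)$. By Step 2, $2(t^2-1)$ kills $c_2(V)$. For large $k$ the $p$-adic valuation of $2(t^2-1)$ is at most $k-j+2$. $\square$

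Combining the last three propositions gives the following statement.

**Proposition 4.5.** *For large $k$ there are integers $a(k)$, $b(k)$ and an unramified class $\gamma_k\in H^3(S/S_k,\mathbb Q_p/\mathbb Z_p)$ such that $\gamma_k$ inflates to $[p^{-a(k)}\omega]$ and $p^{b(k)}\operatorname{Ch}(S/S_k)=0$. Up to $O(1)$,*
$$(a(k),b(k))=\Big(\frac{4k}3,\;k\Big)\ \text{ if }d=3,\qquad (a(k),b(k))=\Big(k,\;k-\frac{k}{d+3}\Big)\ \text{ if }d>3.$$

*Proof.* Multiply the class of Proposition 4.2 by the number $p^e$ of Proposition 4.3, and use Proposition 4.4. $\square$

*Proof of Theorem 1.5.* **Step 1.** The closed subgroup $\Gamma$ is a $p$-adic Lie group, and its Lie algebra $\mathfrak g\subset M_n(\mathbb Q_p)$ is not solvable. Choose a simple ideal $\mathfrak s$ of a Levi subalgebra of $\mathfrak g$, and put $d=\dim\mathfrak s$. There is a homomorphism of Lie algebras $\pi:\mathfrak g\to\mathfrak s$ which is the identity on $\mathfrak s$.

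Let $\Gamma(m)$ be the kernel of $\Gamma\to G_m$. For all large $m$ we have $\Gamma(m)=\exp(\mathfrak g\cap p^mM_n(\mathbb Z_p))$. Fix $m_0\ge2$ in this range, and put $L=\mathfrak s\cap p^{m_0}M_n(\mathbb Z_p)$. Then $[L,L]\subset p^2L$, and $S=\exp L$ is a subgroup of $\Gamma$ with $S_k\subset\Gamma(k)$. So the inclusion induces a homomorphism
$$u:S/S_k\to G_k.$$

Next fix $m\ge m_0$ with $\pi(\mathfrak g\cap p^mM_n(\mathbb Z_p))\subset L$. The formula $\rho(\exp X)=\exp(\pi X)$ defines a homomorphism $\rho:\Gamma(m)\to S$. For $k\ge m$ it sends $\Gamma(k)$ into $S_{k-m}$, so it induces
$$\rho:\Gamma(m)/\Gamma(k)\to S/S_{k-m}.$$

**Step 2.** For large $k$ define
$$\alpha=\operatorname{Cor}_{\Gamma(m)/\Gamma(k)}^{G_k}\,\rho^*\gamma_{k-m}.$$
This class is unramified by Lemma 2.3(i). Its pull-back to $S$ is $[p^{-a(k-m)}\omega']$, where
$$\omega'=\operatorname{Res}^\Gamma_S\operatorname{Cor}^\Gamma_{\Gamma(m)}\rho^*\omega\in H^3(S,\mathbb Q_p)$$
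does not depend on $k$.

We claim that $\omega'$ is a positive integral multiple of $\omega$. Since $\Gamma(m)$ is normal in $\Gamma$, Theorem 2.5(ii) identifies $\omega'$ with
$$\sum_{x\in\Gamma/\Gamma(m)}(\pi\circ\operatorname{Ad}x|_{\mathfrak s})^*\omega\ \in H^3(\mathfrak s,\mathbb Q_p).$$
An endomorphism of the simple Lie algebra $\mathfrak s$ is zero or an automorphism. So each summand is $0$ or $\omega$, and the summand for $x=1$ is $\omega$. This proves the claim.

**Step 3.** By Step 2, $u^*\alpha$ has order at least $p^{a(k-m)-O(1)}$. The group $\operatorname{Ch}(S/S_k)$ is killed by $p^{b(k)}$. In both cases of Proposition 4.5,
$$a(k-m)-b(k)\ge\frac{k}{d+3}-O(1).$$
Lemma 2.3(iii) now gives assertion (i), with $\varepsilon=1/(d+4)$ and $k_0$ sufficiently large. Assertion (ii) follows from Theorem 2.1 and the remark after it. $\square$

*Proof of Corollary 1.6.* Embed $\mathbf G$ as a closed subgroup scheme of some $GL_n$ over $\mathbb Z$, and take $\Gamma=\mathbf G(\mathbb Z_p)$. Its Lie algebra is not solvable. Since $\mathbf G$ is smooth, $G_k=\mathbf G(\mathbb Z/p^k)$.

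Let $p^k$ be the exact power of $p$ dividing $N$, with $k\ge k_0$. Then $G_k$ is a direct factor of $\mathbf G(\mathbb Z/N)$. The class $\alpha$ constructed above pulls back to an unramified class on $\mathbf G(\mathbb Z/N)$ whose restriction to $G_k$ is $\alpha$. Apply Lemma 2.3(iii) and Theorem 2.1 once more. $\square$
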